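\documentclass[10pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}
\usepackage[a4paper,margin=2.7cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}{Question}
\newtheorem{cited}{Theorem}
\renewcommand{\thecited}{\Alph{cited}}

\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\M}{\mathcal M}
\newcommand{\cC}{\mathcal C}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\one}{\mathbf 1}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator*{\Lim}{Lim}

\title[A local-global principle for multiplicative recurrence]{A local-global principle for multiple multiplicative recurrence along linear patterns}
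\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Charamaras, Mountakis and Tsinas conjectured, and Leung and T\'afula proved, a criterion for $\{(an+b)/(cn+d): n\in\N\}$ to be a set of recurrence for actions of $(\N,\times)$. We solve the corresponding multiple recurrence problem for any number of affine-linear forms in any number of variables. Recurrence holds for all actions exactly when there is no obstruction at the real place or at any prime, and every linear relation among the forms is translation invariant. For non-constant forms, the local conditions alone characterize partition regularity of the dilated pattern, which extends Rado's theorem. We also show that this local-global principle fails for quadratic patterns.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The theorems of Rado \cite{Rado} and Szemer\'edi determine which homogeneous linear patterns occur in one class of every finite coloring of $\N$, and in every set of positive density. Since Furstenberg's work \cite{Fur}, such results have been studied as recurrence properties. Bergelson \cite{Ber} began the parallel theory for actions of $(\N,\times)$, which has become a main tool for the partition regularity of quadratic equations \cite{FH,FKM}.

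In the multiplicative theory, inhomogeneous linear patterns are already delicate. Donoso, Le, Moreira and Sun \cite{DLMS} asked when the ratios $(an+b)/(cn+d)$ form a set of recurrence. Charamaras, Mountakis and Tsinas \cite{CMT} found the right condition, proved that it suffices for a single multiplicative function and for finitely generated actions, and conjectured that it suffices in general. Leung and T\'afula \cite{LT} proved this conjecture. For distinct forms, the condition is that $a=c$ and $a\mid\operatorname{lcm}(b,d)$.

These results concern two forms in one variable. Their proofs use the spectral theorem or cliques in a graph, and both tools are tied to pairs. For longer patterns there are sufficient conditions in special cases. Bergelson \cite{Ber} treats arithmetic progressions, and Frantzikinakis \cite[Theorem 2.1]{Fra} treats finitely generated actions along pairwise independent binary linear forms. Particular inhomogeneous patterns have been shown to be partition regular using idempotent ultrafilters, see \cite{DLMRV}. In this article we answer the general question.

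\begin{question}\label{q:main}
For which affine-linear forms $\psi_1,\dots,\psi_r$ on $\Z^d$ does multiple recurrence along $\psi_1(x),\dots,\psi_r(x)$ hold for every measure-preserving action of $(\N,\times)$?
\end{question}

\subsection{Results on multiple recurrence}
A \emph{multiplicative system} $(X,\mu,(T_n)_{n\in\N})$ is a probability space with invertible measure-preserving maps such that $T_{mn}=T_mT_n$.

Throughout, $\psi=(\psi_1,\dots,\psi_r)$ is a tuple of distinct forms
\[
\psi_i(x)=L_i(x)+b_i\qquad(x\in\Z^d),
\]
where $L_i$ is linear and all coefficients are integers. We assume that $I=\{i:L_i\ne0\}$ is non-empty and that $b_i>0$ for $i\notin I$. To exclude degenerate solutions, we call $x\in\Z^d$ \emph{$R$-large} if the numbers $\psi_i(x)$ are distinct and $\psi_i(x)\ge R$ for all $i\in I$. Consider the following conditions.
\begin{itemize}
\item[$(\mathrm L_\infty)$] For every non-empty $J\subseteq I$ there is $v\in\Q^d$ such that $(L_i(v))_{i\in J}$ is a non-zero vector of zeros and ones.
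\item[$(\mathrm L_p)$] There is $x\in\Z_p^d$ such that the non-zero numbers among $\psi_1(x),\dots,\psi_r(x)$ are all equal.
\item[$(\mathrm T)$] If $h_1,\dots,h_r\in\Z$ and $\sum_ih_i\psi_i=0$ identically, then $\sum_ih_i=0$.
\end{itemize}
The first is Rado's columns condition for the linear parts. We say that $\psi$ \emph{satisfies the local conditions} if $(\mathrm L_\infty)$ holds and $(\mathrm L_p)$ holds for every prime $p$.

\begin{theorem}\label{t:rec}
The following are equivalent:
\begin{enumerate}
\item For every multiplicative system, every set $A$ with $\mu(A)>0$ and every $R\in\N$, there is an $R$-large $x\in\Z^d$ with
\[
\mu\big(T_{\psi_1(x)}^{-1}A\cap\dots\cap T_{\psi_r(x)}^{-1}A\big)>0.
\]
\item $\psi$ satisfies the local conditions and $(\mathrm T)$.
\end{enumerate}
\end{theorem}

By the correspondence principle of \cite{Ber}, condition (2) implies that every set of positive upper multiplicative density contains a pattern $k\psi_1(x),\dots,k\psi_r(x)$ with $k\in\N$.

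For $\psi=(an+b,cn+d)$, condition $(\mathrm L_\infty)$ says that $a=c$. The conditions $(\mathrm L_p)$ then say that $a\mid\operatorname{lcm}(b,d)$, and $(\mathrm T)$ is automatic. So we recover the criterion of \cite{CMT,LT}. We record two other special cases.

\begin{corollary}\label{c:eq}
Let $a_1,\dots,a_r,b$ be non-zero integers. Suppose that $\gcd(a_1,\dots,a_r)\mid b$ and that some non-empty subfamily of the $a_i$ has sum zero. Then every set of positive upper multiplicative density contains a dilate of a solution of $a_1y_1+\dots+a_ry_r=b$ in distinct positive integers.
\end{corollary}

This applies to $y_1+y_2-y_3=1$, although the conclusion is false for $y_1+y_2-y_3=0$. It also applies to $2y_1+3y_2-5y_3=1$. There, as for the pair $(6n+3,6n+2)$ discussed in \cite{DLMS,CMT}, different primes need different points in $(\mathrm L_p)$.

The next result contains both Szemer\'edi's theorem for logarithmic density and the theorem of Davenport and Erd\H os \cite{DE} that a set of positive upper logarithmic density has an element dividing another.

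\begin{corollary}\label{c:DE}
Let $L_1,\dots,L_r$ be distinct non-zero integer linear forms satisfying $(\mathrm L_\infty)$. Then every set of positive upper logarithmic density contains distinct numbers
\[
k,\quad k(1+L_1(x)),\quad\dots,\quad k(1+L_r(x)),\qquad k\in\N,\ x\in\Z^d.
\]
\end{corollary}

\subsection{Partition regularity and multiplicative functions}
Let $\M$ be the set of completely multiplicative functions from $\N$ to the unit circle. For colorings, condition $(\mathrm T)$ is not needed.

\begin{theorem}\label{t:col}
Suppose that no $\psi_i$ is constant. The following are equivalent:
\begin{enumerate}
\item For every finite coloring of $\N$ and every $R\in\N$, there are $k\in\N$ and an $R$-large $x$ such that $k\psi_1(x),\dots,k\psi_r(x)$ have the same color.
\item For every finite $\mathcal F\subseteq\M$, $\e>0$ and $R\in\N$, there is an $R$-large $x$ such that $|f(\psi_i(x))-f(\psi_j(x))|<\e$ for all $f\in\mathcal F$ and all $i,j$.
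\item $\psi$ satisfies the local conditions.
\end{enumerate}
\end{theorem}

For homogeneous forms $(\mathrm L_p)$ holds with $x=0$, and this is Rado's theorem. In general it is a version of Rado's theorem in which one may impose congruence conditions and require a given linear form to divide all the variables.

Thus multiplicative functions detect every obstruction for such patterns. One might hope that the same holds in higher degree; compare the discussion of level sets in \cite{FKM}. It does not.

\begin{theorem}\label{t:quad}
For $x\in\N^2$ put $m=6x_1+2$, $n=6x_2+3$ and
\[
(Q_1,Q_2,Q_3,Q_4)(x)=\big(mn,\ n(m+n),\ m(2m+n),\ (m+n)(2m+n)\big).
\]
For every finite $\mathcal F\subseteq\M$ and $\e>0$ there are arbitrarily large $x_1,x_2$ with $|f(Q_i(x))-f(Q_j(x))|<\e$ for all $f\in\mathcal F$ and all $i,j$. However, there is a $4$-coloring of $\N$ with no monochromatic pattern $kQ_1(x),\dots,kQ_4(x)$.
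\end{theorem}

\subsection{Open questions}
Constant forms are allowed in Theorem \ref{t:rec}, but our argument for them uses $(\mathrm T)$.

\begin{question}
Does Theorem \ref{t:col} remain true when one of the forms is constant?
\end{question}

We also do not estimate the number of return times. For pairs in one variable, the next question has a positive answer \cite{LT}.

\begin{question}
In Theorem \ref{t:rec}, does the set of suitable $x$ have positive lower density?
\end{question}

\subsection{Proof strategy}
We homogenize the forms by setting
\[
\Psi_i(k,v)=b_ik+L_i(v),\qquad\Psi=(\Psi_1,\dots,\Psi_r).
\]
Then $\Psi(k,kx)=k\psi(x)$, so we are looking for a homogeneous pattern $\Psi(k,v)$ subject to $k\mid v$.

At finitely many primes, this divisibility can be arranged by adding up local solutions, each of which dominates the others at its own primes (Section \ref{s:glue}). But the sum creates new prime factors of $k$, and the main difficulty is to deal with them.

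For non-constant forms, we make $k$ a fixed number times a prime $p$, using the theorem of Green, Tao and Ziegler. We then impose $p\mid v$ using Tao's entropy decrement argument \cite{Tao} (Section \ref{s:prime}). These tools were combined by Tao and Ter\"av\"ainen \cite{TT} to study correlations of multiplicative functions. Here they are applied to arbitrary sets, and the positivity comes from Ramsey theory. In particular, we need no dichotomy between pretentious and aperiodic functions.

This proves Theorem \ref{t:col}, and also Theorem \ref{t:rec} when the linear parts are translation invariant. In the remaining case a constant form may be present, so the set itself restricts $k$, and we cannot take $k$ to be essentially prime. We instead average logarithmically over $k$ and sieve the cofactors $\psi_i(x)$. This makes each $k\psi_i(x)$ distributed like a typical integer, so the Host--Kra structure theory applies in spite of the divisibility (Section \ref{s:rec}).

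\subsection{Notational conventions}
We write $[N]=\{1,\dots,N\}$, $\T=\R/\Z$, $\one=(1,\dots,1)$ and $L=(L_1,\dots,L_r)$. The letters $p,q$ denote primes, $\ord_p$ is the $p$-adic valuation, and $\widehat\Z=\prod_p\Z_p$. We put $\E^{\log}_{n\le N}a(n)=\frac1{\log N}\sum_{n\le N}a(n)/n$. The symbol $\Lim$ denotes the limit along a fixed non-principal ultrafilter on $\N$. Implied constants may depend on $\psi$. Since $\psi$ factors through the lattice $\Z^d/\ker L$, we may and do assume that $L$ is injective.

\section{Background material}

\subsection{Means}
A \emph{mean} $\fn$ on a countable set is a positive linear functional on the bounded functions that takes the value $1$ at $1$. We write $\E_{v\sim\fn}a(v)$ for its value at $a$, and $\fn(E)$ for its value at $1_E$. Under a mean, any map into a compact metric space has a law, by the Riesz representation theorem. An iterated mean is translation invariant if each of its factors is. We will use the invariant mean $\fm$ on $\N$ given by
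\begin{equation}\label{e:m}
\E_{n\sim\fm}a(n)=\Lim_J\frac1{\log J}\sum_{j\le J}\frac1j\,\E_{n\in[2^j]}a(n).
\end{equation}

We call a mean $\fn$ on $\Z^d$ \emph{escaping} if $\fn\{v:L_i(v)\ge R\}=1$ for all $i\in I$ and all $R$. Suppose that $\fn$ is escaping and invariant under a subgroup of finite index. Then proper affine subspaces are null, so
\begin{equation}\label{e:large}
\fn\{v\in k\Z^d: v/k\text{ is not $R$-large}\}=0\qquad(k,R\in\N).
\end{equation}

\subsection{The theorems of Rado and Szemer\'edi}
Applying $(\mathrm L_\infty)$ repeatedly gives a partition $I=I_1\cup\dots\cup I_m$, vectors $v_1,\dots,v_m\in\Z^d$ and $\Delta_0\in\N$ such that
\begin{equation}\label{e:rado}
L_i(v_j)=\Delta_0\quad(i\in I_j),\qquad L_i(v_j)=0\quad(i\in I_{j'},\ j'>j).
\end{equation}
So if no form is constant, $L(\Q^d)$ is the solution space of a system satisfying the columns condition. A set is \emph{central} if it belongs to a minimal idempotent of $(\beta\N,+)$.

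\begin{cited}[{\cite[Theorem 8.22]{Fur}, \cite{FGR}}]\label{A}
Suppose that no form is constant and that $(\mathrm L_\infty)$ holds. Every central set contains all coordinates of some vector in $L(\Q^d)$. Moreover, for large $N$, every $\ell$-coloring of $[N]$ has $\gg_\ell N^d$ monochromatic vectors in $L(\Q^d)$.
\end{cited}

Let $\fn_0$ be the $\Lim$ of the averages over $\{z\in\Z^d:L(z)\in[N]^r\}$. It is invariant and escaping. Since $L(\Z^d)$ has finite index in $L(\Q^d)\cap\Z^r$, applying Theorem \ref{A} to a dilate of the coloring gives
\begin{equation}\label{e:FGR}
\fn_0\{z:L(z)\text{ is monochromatic}\}\gg_\ell1
\end{equation}
for every $\ell$-coloring of $\N$.

\begin{cited}[\cite{FK,Lei2}]\label{B}
For $\delta>0$ and $k,r\in\N$ there is $c(\delta)=c(\delta,k,r)>0$ with the following property. Let $S$ be an invertible map preserving a probability measure $\nu$, let $\nu(E)\ge\delta$, and let $\ell_1,\dots,\ell_r$ be integer linear forms on $\Z^k$. Then, for every invariant mean on $\Z^k$,
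\[
\E_z\,\nu\big(S^{-\ell_1(z)}E\cap\dots\cap S^{-\ell_r(z)}E\big)\ge c(\delta).
\]
\end{cited}

We recall why the bound is uniform. The finite multidimensional Szemer\'edi theorem \cite{FK} gives $K$ and $c'>0$, depending only on $\delta$ and $r$, such that for each $z$ the measure above is at least $c'$ at one of $z,2z,\dots,Kz$. This bounds the averages over large centered cubes from below. By \cite{Lei2}, all F{\o}lner sequences, and hence all invariant means, give the same average.

\subsection{Linear forms in the primes}
Let $\Lambda$ be the von Mangoldt function, extended by zero to $\Z$.

\begin{cited}[\cite{GT,GT2,GTZ}]\label{C}
Let $\ell_1,\dots,\ell_t$ be fixed integer affine forms on $\Z^k$ whose linear parts are non-zero and pairwise non-proportional. For convex $K\subseteq[-N,N]^k$,
\[
\sum_{n\in K\cap\Z^k}\prod_j\Lambda(\ell_j(n))=\operatorname{vol}\big(K\cap\{\ell_j>0\ \forall j\}\big)\prod_p\beta_p+o(N^k),
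\]
where $\beta_p$ is $(1-1/p)^{-t}$ times the proportion of $n\in\mathbb F_p^k$ at which no $\ell_j$ vanishes.
\end{cited}

\subsection{Nilsequences and the Host--Kra factor}
A \emph{basic nilsequence} is obtained by evaluating a continuous function along the orbit of a point under a translation of a compact nilmanifold. The real basic nilsequences form an algebra that contains the periodic sequences and is closed under composition with continuous functions. A bounded sequence is \emph{null} if its absolute value has average zero under every invariant mean.

\begin{cited}[\cite{Lei1,Lei3}]\label{D}
Let $\varphi_1,\dots,\varphi_r$ be basic nilsequences and $\ell_1,\dots,\ell_r$ integer linear forms on $\Z^k$. For $y\in\Z^r$ put $\Phi(y,z)=\prod_i\varphi_i(y_i+\ell_i(z))$.
\begin{enumerate}
\item There is $n_0\in\N$ with the following property. For each $y$, the average of $\Phi(y,\cdot)$ under a mean invariant under a subgroup of finite index depends only on the law of $z$ modulo $n_0$.
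\item For each $y$ and each invariant mean, $n\mapsto\E_z\Phi(y+n\one,z)$ is the sum of a basic nilsequence and a null sequence.
\end{enumerate}
\end{cited}

Indeed, by \cite{Lei1} the closure of the relevant $\Z^k$-orbit in the product nilmanifold is a finite union of connected subnilmanifolds. Every subgroup of finite index that preserves one of them acts on it minimally, and hence uniquely ergodically. This gives (1). Part (2) is the theorem of \cite{Lei3} on integrals over translates of a subnilmanifold.

We also use the structure theorem of Host and Kra \cite{HK}. Every ergodic system $(Y,\nu,S)$ has a factor $Z_r$, which is an inverse limit of nilsystems, such that every bounded real function $G$ with $\E(G\mid Z_r)=0$ satisfies
\begin{equation}\label{e:HK}
\lim_{N\to\infty}\E_{n^0,n^1\in[N]^{r+1}}\int\prod_{\omega\in\{0,1\}^{r+1}}G\big(S^{n_1^{\omega_1}+\dots+n_{r+1}^{\omega_{r+1}}}\zeta\big)\,d\nu(\zeta)=0.
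\end{equation}
The following lemma is a version of \cite[Proposition 6.1]{HK2}.

\begin{lemma}\label{l:model}
Let $B\subseteq\N$, let $\theta$ be a basic nilsequence with values in $[0,1]$, let $\varpi$ be a real periodic sequence, and let $\fl$ be an invariant mean on $\N$. There are a compact metric system $(Y,S)$, an ergodic measure $\nu$, a point $\xi\in Y$ and a topological factor $Z$ of $Y$ such that:
\begin{enumerate}
\item $1_B(n)=G(S^n\xi)$, $\theta(n)=\theta(S^n\xi)$ and $n=u(S^n\xi)$ for continuous maps $G:Y\to\{0,1\}$, $\theta:Z\to[0,1]$ and $u:Z\to\widehat\Z$;
\item $\xi$ is generic for $\nu$ along intervals $J_N$ whose lengths and left endpoints tend to $+\infty$;
\item the functions $\varphi$ for which $\varphi(S^n\xi)$ is a basic nilsequence are dense in $C(Z)$, and $Z_r$ is a factor of $Z$;
\item $\int\varpi(u)\,G\theta\,d\nu\ge\E_{n\sim\fl}\,\varpi(n)1_B(n)\theta(n)$.
\end{enumerate}
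\end{lemma}

\begin{proof}
Let $Y_0$ be the product of $\{0,1\}^\Z$, the nilmanifold of $\theta$ and $\widehat\Z$, with its natural base point $\xi_0$. The law of $S^n\xi_0$ under $\fl$ is invariant and is supported on the $\omega$-limit set of $\xi_0$. Choose an ergodic component $\nu'$ that is supported on this set and satisfies (4). Let $\pi:Y_0\to Z_r$ be its Host--Kra factor map, and let $\nu$ be the image of $\nu'$ under $\zeta\mapsto(\zeta,\pi\zeta)$.

Choose $\xi_1$ in the support of $\nu'$ such that $(\xi_1,\pi\xi_1)$ is generic for $\nu$. Then $\xi_1=\lim_{n\to\mathcal U}S^n\xi_0$ for a non-principal ultrafilter $\mathcal U$ on $\N$. Since $Z_r$ is distal, the map $\lim_{n\to\mathcal U}S^n$ is a bijection of $Z_r$, so it sends some point $z$ to $\pi\xi_1$. Put $\xi=(\xi_0,z)$. The $\omega$-limit set of $\xi$ contains a generic point for $\nu$, which gives (2). Let $Y$ be the orbit closure of $\xi$, and obtain $Z$ by forgetting the coordinate in $\{0,1\}^\Z$.
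\end{proof}

\begin{lemma}\label{l:char}
In the setting of Lemma \ref{l:model}, suppose that the $L_i$, $i\in I$, are pairwise non-proportional. Let $\tau$ be a probability measure on $Y\times Y^I$ that is invariant under $\mathrm{id}\times\prod_{i\in I}S^{L_i(z)}$ for all $z$ in a subgroup of finite index of $\Z^d$. Suppose that its marginals indexed by $I$ are bounded by a multiple of $\nu$. Then, for bounded real $H$ and $G_i$,
\[
\int H\otimes\bigotimes_{i\in I}G_i\,d\tau=\int H\otimes\bigotimes_{i\in I}\E(G_i\mid Z)\,d\tau .
\]
\end{lemma}

\begin{proof}
It suffices to show that the left side vanishes if $\E(G_i\mid Z)=0$ for some $i$. Choose $z_1,\dots,z_{r+1}$ in the subgroup such that all $L_i(z_l)$ equal the same $a\in\N$, and every $L_j$ with $j\in I\setminus\{i\}$ vanishes at some $z_l$. Translate by $\sum_ln_lz_l$ and average over $n\in[N]^{r+1}$. Every factor except $G_i$ is independent of some $n_l$.

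After $r+1$ applications of Cauchy--Schwarz, the $2^{r+1}$-th power of the integral is bounded by a constant times the average in \eqref{e:HK}, with $G_i$ in place of $G$ and $S^a$ in place of $S$. Restricting a pair $(n_l^0,n_l^1)$ to multiples of $a$ discards only non-negative terms. So this average is at most $a^{2r+2}$ times the one for $S$ with range $[aN]$, which tends to zero.
\end{proof}

\section{Necessity of the conditions}

In this section we prove (1)$\implies$(2) in Theorem \ref{t:rec} and (1)$\implies$(2)$\implies$(3) in Theorem \ref{t:col}.

Let $\mathcal F\subseteq\M$ be finite. Coloring $n$ by the short arcs that contain the numbers $f(n)$, $f\in\mathcal F$, gives (1)$\implies$(2) in Theorem \ref{t:col}. Similarly, (1) of Theorem \ref{t:rec}, applied to the rotation by $(f(n))_{f\in\mathcal F}$ and a small ball, gives statement (2) of Theorem \ref{t:col}, now with constant forms allowed. So it suffices to prove the next two propositions. The first uses the same kinds of characters as \cite[Section 3]{CMT}.

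\begin{proposition}
Statement (2) of Theorem \ref{t:col} implies the local conditions.
\end{proposition}

\begin{proof}
Consider the countably many functions
\[
n\mapsto e^{\sqrt{-1}\,t\log n},\qquad n\mapsto\chi(np^{-\ord_pn})\,e^{2\pi\sqrt{-1}\,t\ord_pn},
\]
where $t\in\Q$, $p$ is prime and $\chi$ is a Dirichlet character modulo a power of $p$. There are $n$-large points $x_n$ such that $f(\psi_i(x_n))\overline{f(\psi_j(x_n))}\to1$ for all these $f$ and all $i,j$.

Let $J\subseteq I$ be non-empty. Along a subsequence, $(\psi_i(x_n))_{i\in J}$ divided by its largest entry converges to a vector $y\in[0,1]^J$ with an entry equal to $1$. The largest entry tends to infinity, so $y$ lies in the image of $\R^d$ under $(L_i)_{i\in J}$. If $y_i>0$, then $t\log y_i\in2\pi\Z$ for all $t\in\Q$, so $y_i=1$. Being rational, $y$ lies in the image of $\Q^d$. This proves $(\mathrm L_\infty)$.

For a prime $p$, pass to a subsequence with $x_n\to x\in\Z_p^d$. The functions of the second kind extend continuously to $\Q_p^\times$ and separate its points. Hence the non-zero $\psi_i(x)$ are equal.
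\end{proof}

\begin{proposition}
Statement (1) of Theorem \ref{t:rec} implies $(\mathrm T)$.
\end{proposition}

\begin{proof}
We use the action by dilations, as in \cite[Section 2.1]{Fra}. Suppose that $\sum h_i\psi_i=0$ and $h=\sum h_i\ne0$. Let $X=\operatorname{Hom}(\Q,\T)$ with Haar measure, and let $(T_n\omega)(a)=\omega(na)$. Let $A$ consist of the $\omega$ for which $\omega(1)$ is within $1/(4\sum|h_i|)$ of $1/(2h)$. Then $\mu(A)>0$. If $T_{\psi_i(x)}\omega\in A$ for all $i$, then $0=\sum h_i\omega(\psi_i(x))$ is within $1/4$ of $1/2$, which is impossible.
\end{proof}

\section{Gluing local solutions}\label{s:glue}

In Sections \ref{s:glue}--\ref{s:rec} we assume the local conditions. Call $x\in\Q^d$ \emph{special} if $\psi(x)=c\,\iota$ for some $c\in\Q^\times$ and $\iota\in\{0,1\}^r$. Call $g=(k,v)\in\Q^{1+d}$ \emph{integral at $p$} if $k\ne0$ and $v/k\in\Z_p^d$. The latter property is $p$-adically open and is preserved by scaling.

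The points allowed in $(\mathrm L_p)$ are the $\Z_p$-points of finitely many affine subspaces defined over $\Q$. So each $\Z_p^d$ contains a special point. Fix a special point $x_0$, let $p_1,\dots,p_s$ be the primes dividing its denominators, and fix special points $x_j\in\Z_{p_j}^d$. For a finite set $P$ of primes put
\[
P_j=P\cap\{p_j\}\quad(1\le j\le s),\qquad P_0=P\setminus\{p_1,\dots,p_s\}.
\]
Thus $(1,x_j)$ is integral at every prime of $P_j$.

\begin{lemma}\label{l:weak}
Let $\cC_0,\dots,\cC_s\subseteq\Q^{1+d}$ be finite, and suppose that the elements of $\cC_j$ are integral at all primes of $P_j$. Then there are $\lambda_j\in\N$ such that every element of $\sum_j\lambda_j\cC_j$ lies in $\Z^{1+d}$ and is integral at all primes of $P$.
\end{lemma}

\begin{proof}
Take $\lambda_j=\lambda\prod_{p\in P\setminus P_j}p^n$, where $\lambda$ is a common denominator. If $p\in P_j$ and $g_l\in\cC_l$, then $\lambda_j^{-1}\sum_l\lambda_lg_l\to g_j$ in $\Q_p^{1+d}$ as $n\to\infty$.
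\end{proof}

We now choose the $\cC_j$ so that their sum has a Ramsey property for every choice of the $\lambda_j$. Sums of Rado configurations were considered in \cite{DH}.

\begin{lemma}\label{l:ramsey}
Suppose that no form is constant. For every $\ell$ there are finite sets
\[
\cC_j\subseteq\{(k,v)\in\N\times\Z^d: v/k\in x_j+\Z^d\}\qquad(0\le j\le s)
\]
such that, for all $\lambda_j\in\N$ and every $\ell$-coloring of $\Q$, some $g\in\sum_j\lambda_j\cC_j$ has $\Psi(g)$ monochromatic.
\end{lemma}

\begin{proof}
First consider a single special point $x$, with $\psi(x)=c\,\iota$. Given a coloring of $\Q$, let $C$ be the color class in $\N$ that belongs to a fixed minimal idempotent. Choose $a\in C$ such that $C-a$ also belongs to it, and put $k=a/c$. Every set $C\cap(C-a)\cap n\N$ is central. If $n$ is sufficiently divisible, Theorem \ref{A} gives $z\in\Z^d$ with all $kL_i(z)$ in this set. Then $\Psi(k,k(x+z))=a\iota+kL(z)\in C^r$.

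By compactness, finitely many such vectors $(k,k(x+z))$ suffice for all colorings with a given number of colors. All their first coordinates have the sign of $c$. After a common scaling, which preserves the Ramsey property, they lie in $\N\times\Z^d$.

Choose the $\cC_j$ in this way successively. Let $F_j$ be the set of coordinates of the vectors in $\Psi(\cC_j)$, and let $\cC_j$ work for $\ell^{|F_0|\cdots|F_{j-1}|}$ colors. Given an $\ell$-coloring $\chi$, color $b\in\Q$ by
\[
\big(\chi(\lambda_0a_0+\dots+\lambda_{s-1}a_{s-1}+\lambda_sb)\big)_{a_j\in F_j}.
\]
Choose $g_s\in\cC_s$ with $\Psi(g_s)$ monochromatic, and continue inductively with the coloring $a\mapsto\chi(a+\lambda_s\Psi_1(g_s))$.
\end{proof}

Condition $(\mathrm T)$ says that $\one$ lies in the image of $\Psi$. When it holds, we fix
\[
e=(e_0,e')\in\Q\times\Q^d\quad\text{with}\quad\Psi(e)=\one .
\]

\begin{definition}
A \emph{$\delta$-configuration at $P$} is a pair $(F,\cC)$ with the following properties. First, $F$ is a non-empty finite list of integers, and $\cC\subseteq\Z^{1+d}$ is a finite set of vectors integral at all primes of $P$. Second, every set that contains at least $\delta|F|$ entries of $F$ contains all coordinates of $\Psi(g)$ for some $g\in\cC$.

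An integer $M$ is \emph{adapted} to $(F,\cC)$ if its set of prime factors is $P$, $Me\in\Z^{1+d}$, and for all $p\in P$ and $(k,v)\in\cC$, both $M$ and the coordinates of $Me$ have valuation greater than $\ord_pk$.
\end{definition}

Adapted integers exist whenever $P$ contains the primes dividing the denominators of $e$.

\begin{lemma}\label{l:dense}
Assume $(\mathrm T)$. For every $\delta>0$ there is $C(\delta)$ such that, for every finite set $P$ of primes, there is a $\delta$-configuration at $P$ with $|\cC|\le C(\delta)$.
\end{lemma}

\begin{proof}
Write $\psi(x_j)=c\,\iota$. Let $\rho>1$ be an integer divisible by a high power of each prime of $P_j$, and put $a_n=\rho^{-n}$. Let $F_j=\{a_1,\dots,a_{N_j}\}$, and let $\cC_j$ consist of the vectors
\[
g=a_ne+c^{-1}(a_{n'}-a_n)(1,x_j)\qquad(1\le n<n'\le N_j).
\]
For $p\in P_j$, the vector $cg/a_{n'}$ is $p$-adically close to $(1,x_j)$, so $g$ is integral at $p$. The coordinates of $\Psi(g)$ lie in $\{a_n,a_{n'}\}$. Hence every subset of $F_j$ of density at least $2/N_j$ contains the coordinates of some $\Psi(g)$ with $g\in\cC_j$.

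Consider a subset of $F_0\times\dots\times F_s$ of density at least $\delta$, and take $N_0\ge4/\delta$. A proportion at least $\delta/2$ of its fibers in the direction of $F_0$ have density at least $\delta/2$. So a single $g_0\in\cC_0$ works for a proportion at least $\delta/(2N_0^2)$ of the fibers. Repeat the argument in $F_1\times\dots\times F_s$. This determines the $N_j$ in terms of $\delta$ alone, and produces $g_j\in\cC_j$ such that $(\Psi_i(g_0),\dots,\Psi_i(g_s))$ lies in the subset for every $i$.

Finally, take the $\lambda_j$ from Lemma \ref{l:weak}, multiplied by a common denominator of the $F_j$. Let $F$ be the list of all sums $\sum\lambda_jm_j$ with $m_j\in F_j$, and let $\cC=\sum\lambda_j\cC_j$.
\end{proof}

\section{Imposing divisibility by a large prime}\label{s:prime}

The next proposition turns a positive density of homogeneous patterns into a pattern with $k\mid v$. It is essential that $w$ depends only on $\eta$ and $\psi$.

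\begin{proposition}\label{p:prime}
Suppose that no form is constant. For every $\eta>0$ there is $w$ with the following property. Let $k\in\Z$, $M\in\N$ and $D=\gcd(k,M)$, and suppose that every prime $p\le w$ divides $M/D$. Let $\fn$ be an escaping mean on $D\Z^d$ that is invariant under $M\Z^d$. If $B\subseteq\N$ satisfies
\[
\E_{n\sim\fm}\,\fn\{v:\Psi(k+Mn,v)\in B^r\}\ge\eta,
\]
then for every $R$ there are a prime $p$ and an $R$-large $x$ with $Dp\,\psi(x)\in B^r$.
\end{proposition}

\begin{proof}
Dividing $k$, $M$ and $v$ by $D$ and replacing $B$ by $\{n:Dn\in B\}$, we may assume that $D=1$. Put
\[
\alpha(n)=\fn\{v:\Psi(n,v)\in B^r\},
\]
and suppose that the conclusion fails for some $R$.

\smallskip\noindent\emph{Step 1: $\sum_p\alpha(p)/p<\infty$.}
We use the entropy decrement argument of \cite{Tao,TT}, writing $\mathbb H$ for entropy and $\mathbb I$ for mutual information. Choose $v^*\in M\Z^d$ with all $L_i(v^*)\ne0$. For $v\sim\fn$ consider the finite-valued random variables
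\[
\mathbf X_H=\big(1_B(L_i(v)+n)\big)_{i\le r,\ |n|\le H|L_i(v^*)|},\qquad\mathbf Y_j=(v\bmod p)_{p\le2^j,\ p\nmid M}.
\]
By invariance, the residues $v\bmod p$ with $p\nmid M$ are uniform and independent. Put $H_j=K2^j$. We choose the integer $K$ so large that $\mathbf X_{H_j}$ determines $1_B(\Psi_i(p,v+Ma))$ for all $i$, all $p\le2^j$ and all $a\in\{0,\dots,p-1\}^d$.

Let $p\le2^j$ with $p\nmid M$. For $\rho\in\mathbb F_p^d$, let $a(\rho)\in\{0,\dots,p-1\}^d$ satisfy $\rho+Ma(\rho)\equiv0\pmod p$. The condition $\Psi(p,v+Ma(\rho))\in B^r$ depends only on the pair $(\mathbf X_{H_j},\rho)$. If $\rho$ is uniform and independent of $v$, it has probability $\alpha(p)$, by invariance. If instead $\rho=v\bmod p$, then $v+Ma(\rho)=px$ with $x\in\Z^d$, and the condition reads $p\psi(x)\in B^r$. This has probability zero, by our assumption and \eqref{e:large}.

Thus the joint law of $\mathbf X_{H_j}$ and $v\bmod p$ is supported on a set of measure at most $1-\alpha(p)$ for the product of their laws. By Jensen's inequality,
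\[
\mathbb I(\mathbf X_{H_j};v\bmod p)\ge-\log(1-\alpha(p))\ge\alpha(p).
\]
The chain rule and the independence of the residues give
\[
\mathbb H(\mathbf X_{H_j}\mid\mathbf Y_j)\le\mathbb H(\mathbf X_{H_j}\mid\mathbf Y_{j-1})-\sum_{2^{j-1}<p\le2^j,\ p\nmid M}\alpha(p).
\]
On the other hand, $\mathbf X_{2H}$ is determined by the values of $\mathbf X_H$ at $v\pm Hv^*$, and translation permutes the values of $\mathbf Y_j$. Hence $\mathbb H(\mathbf X_{H_{j+1}}\mid\mathbf Y_j)\le2\,\mathbb H(\mathbf X_{H_j}\mid\mathbf Y_j)$. So the non-negative numbers $h_j=2^{-j}\mathbb H(\mathbf X_{H_j}\mid\mathbf Y_{j-1})$ satisfy
\[
h_{j+1}\le h_j-2^{-j}\sum_{2^{j-1}<p\le2^j,\ p\nmid M}\alpha(p).
\]
Summing over $j$ proves the claim.

\smallskip\noindent\emph{Step 2: passing from primes to integers.}
This comparison follows the idea of \cite{FHK}. With $\phi$ denoting Euler's function, put
\[
\vartheta(n)=\Big(\frac{\phi(M)}M\Lambda(k+Mn)-1\Big)1_{[N]}(n).
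\]
Choose $\Delta\in\N$ and $u_i\in\Z^d$ with $L_i(u_i)=\Delta b_i$, and take $w\ge\Delta$. In $\sum_n\vartheta(n)\alpha(k+Mn)$, substitute $n=n_0+\Delta(n_1+\dots+n_r)$, sum over $n_0$ and average over $n_1,\dots,n_r\in[N]$. Only $O(N)$ values of $n_0$ contribute.

In the definition of $\alpha$, translate $v$ by $-M\sum_jn_ju_j$. The $i$-th coordinate of the pattern becomes
\[
b_i(k+Mn_0)+L_i(v)+M\sum_{j=1}^rn_j\big(\Delta b_i-L_i(u_j)\big),
\]
which does not depend on $n_i$. We apply Cauchy--Schwarz $r$ times for fixed $n_0$ and $v$, and then H\"older's inequality in $n_0$. This gives
\[
\Big|\frac1N\sum_n\vartheta(n)\alpha(k+Mn)\Big|^{2^r}\ll\frac1N\sum_{n_0}\E_{n^0,n^1\in[N]^r}\prod_{\omega\in\{0,1\}^r}\vartheta\Big(n_0+\Delta\sum_jn_j^{\omega_j}\Big).
\]

Expand the product and apply Theorem \ref{C} to each term. The cutoffs define the same convex body for all terms, of volume $O(N^{2r+1})$. The factors $\beta_p$ with $p\mid M$ cancel the powers of $\phi(M)/M$. If $p\nmid M$, then $p>w$ and the linear parts are pairwise non-proportional modulo $p$, so $\beta_p=1+O(p^{-2})$. The main terms therefore cancel up to $O(1/w)$, and the right side is $O(1/w)+o(1)$. Prime powers are negligible, so
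\[
\E_{n\in[2^j]}\alpha(k+Mn)\le O_{k,M}\Big(j2^{-j}\sum_{p\le|k|+M2^j}\alpha(p)\Big)+O\big(w^{-2^{-r}}\big)+o_{j\to\infty}(1).
\]
By Step 1, the first term on the right, divided by $j$, is summable over $j$. By \eqref{e:m}, we get $\E_{n\sim\fm}\alpha(k+Mn)\ll w^{-2^{-r}}$. This is less than $\eta$ when $w$ is large, a contradiction.
\end{proof}

\section{Concluding the proof of Theorem \ref{t:col}}

It remains to prove (3)$\implies$(1). Extend the given coloring to $\Q$, using one new color for $\Q\setminus\N$, and let $\ell$ be the total number of colors. Take the $\cC_j$ from Lemma \ref{l:ramsey} and put $\ell'=\ell\prod_j|\cC_j|$. Let $\eta'$ be the lower bound in \eqref{e:FGR} for $\ell'$ colors, and let $w$ be given by Proposition \ref{p:prime} for $\eta=\eta'/\ell'$.

Let $P$ consist of the primes up to $w$ and the primes dividing the first coordinates of the elements of $\cC_0$. Take the $\lambda_j$ from Lemma \ref{l:weak}. Choose $M$ with set of prime factors $P$ such that $\ord_pM>\ord_pk$ for all $p\in P$ and all $(k,v)\in\sum\lambda_j\cC_j$.

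Fix $n\in\N$. For each $t\in\N$, apply Lemma \ref{l:ramsey} to the coloring shifted by $Mt$, with $\lambda_0+Mn$ in place of $\lambda_0$. We obtain $(g_0,\dots,g_s)\in\prod\cC_j$ and a color class $B$ such that, with $g=\sum\lambda_jg_j$,
\[
\Psi(g+Mng_0)+Mt\one\in B^r .
\]
Color $t$ by the data $(g_0,\dots,g_s,B)$. This uses at most $\ell'$ colors. If all the $L_i(z)$ receive these data, then
\begin{equation}\label{e:mono}
\Psi\big(g+Mng_0+(0,Mz)\big)\in B^r .
\end{equation}
Apply \eqref{e:FGR}, average over $n\sim\fm$ and use the pigeonhole principle. For one choice of the data, \eqref{e:mono} holds with mean at least $\eta$ under $\E_{n\sim\fm}\E_{z\sim\fn_0}$. Since $\fn_0$ is escaping, $B\subseteq\N$.

Write $g=(k,v)$ and $g_0=(k_0,v_0)$, and put $M'=Mk_0$. The prime factors of $M'$ lie in $P$, so $D=\gcd(k,M')$ is the part of $k$ composed of primes of $P$. It divides $M$, and it divides $v$ because $g$ is integral at these primes. Every prime of $P$ divides $M'/D$.

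Let $\fn$ be the law of $v+Mz$ for $z\sim\fn_0$. It is escaping, is supported on $D\Z^d$ and is invariant under $M\Z^d$. The invariance absorbs the shift $Mnv_0$ in \eqref{e:mono}, so
\[
\E_{n\sim\fm}\,\fn\{v':\Psi(k+M'n,v')\in B^r\}\ge\eta .
\]
Proposition \ref{p:prime}, with modulus $M'$, completes the proof. \qed

\section{Recurrence for general multiplicative systems}\label{s:rec}

We now assume $(\mathrm T)$ as well as the local conditions, and prove (2)$\implies$(1) in Theorem \ref{t:rec}. We deduce it from a statement about sets of integers.

\begin{proposition}\label{p:sets}
For every $\delta\in(0,1]$ there are a finite list $F$ of integers and $M\in\N$ with the following property. If $B\subseteq\N$ satisfies
\begin{equation}\label{e:dens}
\limsup_{N\to\infty}\ \E_{m\in F}\,\E^{\log}_{t\le N}1_B(m+Mt)\ge\delta,
\end{equation}
then for every $R$ there are $k\in\N$ and an $R$-large $x$ with $k\psi(x)\in B^r$.
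\end{proposition}

\begin{proof}[Proof of Theorem \ref{t:rec}]
Suppose that $\bigcap_iT_{\psi_i(x)}^{-1}A$ is null for every $R$-large $x$. Then for almost every $\omega\in X$, the set $B_\omega=\{n:T_n\omega\in A\}$ contains no pattern $k\psi(x)$ with $x$ $R$-large. Take $F$ and $M$ for $\delta=\mu(A)/2$. By Fatou's lemma, the integral over $\omega$ of the left side of \eqref{e:dens}, with $B=B_\omega$, is at least $\mu(A)$. So \eqref{e:dens} holds on a set of $\omega$ of positive measure, a contradiction.
\end{proof}

Given $B$, we choose a sequence of $N$ realizing the upper limit in \eqref{e:dens}, and let $\fl$ be the $\Lim$ of the logarithmic averages along it. It is an invariant mean on $\N$, and for bounded $a$,
\begin{equation}\label{e:class}
\E_{t\sim\fl}\,a(m+Mt)=M\,\E_{n\sim\fl}\,1_{n\equiv m\ (M)}\,a(n).
\end{equation}
The proof of Proposition \ref{p:sets} splits according to whether $e_0$ vanishes.

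\subsection{The case $e_0=0$}
Here $L(e')=\one$, so no form is constant. Put $\delta'=\delta/(2C(\delta/2))$ and $\eta=c(\delta',1+d,r)$, with the constants of Lemma \ref{l:dense} and Theorem \ref{B}. Take $w$ from Proposition \ref{p:prime}. Let $P$ consist of the primes up to $w$ and those dividing the denominators of $e$. Let $(F,\cC)$ be a $(\delta/2)$-configuration at $P$ with $|\cC|\le C(\delta/2)$, and let $M$ be adapted to it.

Suppose that $B$ satisfies \eqref{e:dens}. For a set of $t$ of mean at least $\delta/2$, the set $B-Mt$ contains at least $\delta|F|/2$ entries of $F$. So for some $g=(k,v)\in\cC$, the set
\[
B'=\{t:\Psi(g)+Mt\one\in B^r\}
\]
has $\fl(B')\ge\delta'$. Apply Theorem \ref{B} to the law of $(1_{B'}(t+j))_{j\in\Z}$ under $\fl$. This gives
\[
\E_{n\sim\fm}\E_{z\sim\fn_0}\E_{t\sim\fl}\prod_i1_{B'}\big(t+\Psi_i(n,z)\big)\ge\eta .
\]
Whenever the product is $1$, we have $\Psi(k+Mn,\,v+Mz+Mte')\in B^r$.

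Let $\fn$ be the law of $v+Mz+Mte'$ under $\E_{z\sim\fn_0}\E_{t\sim\fl}$. It is escaping and invariant under $M\Z^d$. Put $D=\gcd(k,M)$. Since $M$ is adapted and $g$ is integral at $P$, the mean $\fn$ is supported on $D\Z^d$, and every prime of $P$ divides $M/D$. Proposition \ref{p:prime} gives the required pattern. \qed

\subsection{The case $e_0\ne0$}
In this case the $L_i$, $i\in I$, are pairwise non-proportional. Indeed, $(\mathrm L_\infty)$ forces proportional linear parts to be equal, and then $\Psi(e)=\one$ forces the constant terms to be equal. There is at most one constant form. If there is one, we call it $\psi_1$, and then $e_0=1/b_1>0$.

Let $P$ consist of the primes up to $2r$, the primes dividing the numerator of $e_0$ or a denominator of $e$, and the primes modulo which one of the $L_i$, $i\in I$, vanishes or two of them become proportional. By Lemma \ref{l:dense}, it suffices to prove the following.

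\begin{proposition}\label{p:composite}
Let $(F,\cC)$ be a $(\delta^2/8)$-configuration at $P$, and let $M$ be adapted to it. Then $F$ and $M$ have the property stated in Proposition \ref{p:sets}.
\end{proposition}

We prove this in four steps. Let $B$ satisfy \eqref{e:dens}, put
\[
\eta=(\delta^2/8)^r\,c\big(\delta^2/(4|\cC|),d,r\big),
\]
and fix $\e>0$ with $6M\e\le\delta^2$ and $(2r+2)M\e<\eta$.

\subsubsection{Choosing a model}
Project $1_B$ orthogonally onto the closure of the real basic nilsequences in the Hilbert space defined by $\fl$. Let $\theta$ be a basic nilsequence within $\e$ of the projection. Truncating $\theta$ to $[0,1]$ does not increase its distance to $1_B$, and hence, by Pythagoras' theorem, does not increase its distance to the projection. So we may assume that $0\le\theta\le1$ and that
\begin{equation}\label{e:theta}
\big|\E_{n\sim\fl}(1_B-\theta)(n)a(n)\big|\le\e
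\end{equation}
for every real basic nilsequence $a$ with $|a|\le1$. By \eqref{e:class}, \eqref{e:theta} and Cauchy--Schwarz,
\[
\E_{m\in F}\E_{t\sim\fl}(1_B\theta)(m+Mt)\ge(\delta-M\e)^2-M\e\ge\delta^2/2 .
\]
Apply Lemma \ref{l:model} with $\varpi(n)=M\,\E_{m\in F}1_{n\equiv m\ (M)}$, and put $h=G\theta$.

Let $\overline G=\E(G\mid Z)$. Choose a continuous $\varphi:Z\to[0,1]$ such that $\|\overline G-\varphi\|_{L^1(\nu)}\le\e$ and $\varphi(n):=\varphi(S^n\xi)$ is a basic nilsequence. Let $n_0$ be given by Theorem \ref{D}(1) for the product $\prod_{i\in I}\varphi(y_i+L_i(z))$. Let $W$ be a product of powers of the primes outside $P$ that divide $n_0$, with positive exponents so large that
\begin{equation}\label{e:W}
\sum_{q\mid W}q^{-\ord_qW}\le\e .
\end{equation}
Choose $\lambda\in\N$ with $\lambda\equiv1\pmod M$ and $W\mid\lambda$, and put $\Gamma=MW\Z^d$. We call a prime \emph{generic} if it does not divide $MW$. Generic primes do not divide $n_0$.

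\subsubsection{A lower bound without divisibility}
Let $\nu_0$ be $\nu$ conditioned on $u\equiv0\pmod M$. By Lemma \ref{l:model}(4), the function $\E_{m\in F}h(S^{\lambda m}\zeta)$ has $\nu_0$-integral at least $\delta^2/2$. So on a set of $\zeta$ of measure at least $\delta^2/4$, we have $h(S^{\lambda m}\zeta)\ge\delta^2/8$ for at least $\delta^2|F|/8$ entries $m$. Hence there is $g\in\cC$ such that, with $a=\Psi(\lambda g)$,
\[
\nu_0\{\zeta:h(S^{a_i}\zeta)\ge\delta^2/8\text{ for all }i\}\ge\delta^2/(4|\cC|).
\]
Apply Theorem \ref{B} to this set and the map $S^{MW}$, and use that $h\le G$ and $h\le\theta$. With $\E_{z\in\Gamma}$ denoting an invariant mean on $\Gamma$, we get
\begin{equation}\label{e:J}
\E_{z\in\Gamma}\int\theta(S^{a_1}\zeta)\prod_{i\in I}G(S^{a_i+L_i(z)}\zeta)\,d\nu_0(\zeta)\ge\eta .
\end{equation}
Here and below, the factor in front of the product over $I$ belongs to the constant form. It is to be read as $1$ if there is none.

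The law of $(\zeta,(S^{a_i+L_i(z)}\zeta)_{i\in I})$ satisfies the hypotheses of Lemma \ref{l:char}, with marginals at most $M\nu$. So in \eqref{e:J} we may replace $G$ by $\overline G$, and then by $\varphi$ at a cost of $rM\e$. Let $\sigma$ be the sign of $e_0$, and put
\[
y_i(t,z)=a_i+\sigma Mt+L_i(z),\qquad\beta(t)=\E_{z\in\Gamma}\prod_{i\in I}\varphi(y_i(t,z)).
\]
The integrand now gives a basic nilsequence along the orbit of $\xi$. By Lemma \ref{l:model}(2) and Theorem \ref{D}(1), its $\nu_0$-integral equals its mean over the points $S^{\sigma Mt}\xi$, $t\sim\fl$. By Theorem \ref{D}(1) again, we may exchange the means over $z$ and $t$. Therefore
\[
\E_{t\sim\fl}\,\theta(a_1+Mt)\beta(t)\ge\eta-rM\e .
\]
If there is a constant form, then $\sigma=1$. By Theorem \ref{D}(2), $\beta(t)$ is then the value at $a_1+Mt$ of a basic nilsequence plus a null sequence, and we may truncate the nilsequence to $[0,1]$. So \eqref{e:class} and \eqref{e:theta} give
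\begin{equation}\label{e:beta}
\E_{t\sim\fl}\,1_B(a_1+Mt)\beta(t)\ge\eta-(r+1)M\e .
\end{equation}

\subsubsection{Imposing divisibility}
Write $\lambda g+\sigma Mte=(k_t,v_t)\in\Z^{1+d}$. Then $k_t=k_0+|e_0|Mt$, and the prime factors of the integer $|e_0|M$ lie in $P$. We ignore the finitely many $t\in\N$ with $k_t\le0$. For $z\in\Gamma$ put
\[
x=x(t,z)=\frac{v_t+z}{k_t}=\frac{e'}{e_0}+\frac{z-z_*}{k_t},\qquad\text{where }z_*=k_0\frac{e'}{e_0}-v_0 .
\]
Then $y_i(t,z)=k_t\psi_i(x)$ for every $i$.

Since $M$ is adapted, $x\in\Z_p^d$ for all $p\in P$. For $q\mid W$, both $z$ and $z_*$ lie in $W\Z_q^d$, so $x\in\Z_q^d$ unless $\ord_qk_t>\ord_qW$. We call $t$ \emph{exceptional} if this inequality holds for some $q\mid W$. By \eqref{e:W}, the exceptional $t$ have density at most $\e$.

For $t\le N$ define
\[
\Omega_{t,N}=\big\{z\in\Gamma:\ x\in\Z_q^d\text{ and }\psi_i(x)\in\Z_q^\times\text{ for all }i\in I\text{ and all generic }q\le k_N\big\}.
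\]
This set is non-empty and is cut out of $\Gamma$ by finitely many congruences modulo powers of generic primes. If $t$ is not exceptional and $z\in\Omega_{t,N}$, then $x\in\Z^d$.

We average over $z$ with a mean adapted to the model. To avoid a clash of notation, write $z_1,\dots,z_m$ for the vectors in \eqref{e:rado}. Let $\E^*_n$ be the $\Lim$ of the averages over $\{n:\Delta_0n\in J_{N'}\}$ as $N'\to\infty$. Define
\[
\E_{z\sim\fn}H(z)=\E_{z'\in\Z^d}\,\E^*_{n_m}\cdots\E^*_{n_1}H(z'+n_1z_1+\dots+n_mz_m),
\]
where the outer mean is invariant. Then $\fn$ is invariant and escaping. Put
\[
C(t,N)=\E_{z\sim\fn}\Big(\prod_{i\in I}1_B(y_i(t,z))\ \Big|\ z\in\Omega_{t,N}\Big).
\]

Let $i\in I_j$. Then $y_i(t,z)$ does not depend on $n_1,\dots,n_{j-1}$, and it equals $\Delta_0n_j$ plus a function of the outer variables. By Lemma \ref{l:model}(2), when $n_j$ is restricted to a residue class, the law of $S^{y_i}\xi$ is $\nu$ conditioned on a residue class of $u$. So the law of $S^{y_i}\xi$ given $z\in\Omega_{t,N}$ has the form $\rho_{i,t,N}(u)\,d\nu$ with $\rho_{i,t,N}$ periodic. Since $u(S^{y_i}\xi)=y_i$, the function $\rho_{i,t,N}$ is the density of the law of $y_i$ in $\widehat\Z$.

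Lemma \ref{l:char} applies to the joint law of the points $S^{y_i}\xi$ given $z\in\Omega_{t,N}$. So in $C(t,N)$ we may replace $G$ by $\overline G$, and then by $\varphi$ with an error controlled by the marginals. The sets $\Omega_{t,N}$ and $\Gamma$ have the same distribution modulo $n_0$, so by Theorem \ref{D}(1) the resulting average is $\beta(t)$. Hence
\begin{equation}\label{e:C}
C(t,N)\ge\beta(t)-\sum_{i\in I}\int|\overline G-\varphi|\,\rho_{i,t,N}(u)\,d\nu .
\end{equation}

\subsubsection{Concluding the proof}
Each $\rho_{i,t,N}$ is concentrated on a very small set. The purpose of the sieve conditions is to make their average well behaved.

\begin{lemma}\label{l:sieve}
For $i\in I$, the functions $\E^{\log}_{t\le N}\rho_{i,t,N}$ converge weakly in $L^2(\widehat\Z)$ to $M\,1_{u\equiv a_i\ (M)}$ as $N\to\infty$.
\end{lemma}

\begin{proof}
In this proof, implied constants may depend on everything except $t$ and $N$. Given $t$ and $N$, the components of $y_i$ in the rings $\Z_q$ are independent. For generic $q\le k_N$ we have $y_i=k_t\psi_i(x)$, where $x$ is uniform on
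\[
\{x\in\Z_q^d:\psi_j(x)\in\Z_q^\times\text{ for all }j\in I\}.
\]
The $L_j$ are pairwise non-proportional modulo $q$. So on each fiber of $\psi_i$, the other conditions hold with probability between $1-r/q$ and $1$. Thus the law of $\psi_i(x)$ has density $1+O(1/q)$ with respect to the uniform law on $\Z_q^\times$. This density has mean $1$, so its square has mean $1+O(q^{-2})$.

It follows that the factor of $\rho_{i,t,N}$ at $q$ is supported on $\{\ord_qu=\ord_qk_t\}$ and has squared $L^2$-norm
\[
q^{\ord_qk_t}(1-1/q)^{-1}\big(1+O(q^{-2})\big).
\]
The factors at the primes dividing $MW$ are bounded, and those at generic primes $q>k_N$ equal $1$. Let $\kappa_t$ be the part of $k_t$ composed of generic primes. By Mertens' theorem,
\[
\|\rho_{i,t,N}\|_2^2\ll\kappa_t\log N .
\]
Moreover, functions with different values of $\kappa_t$ have disjoint supports. The integers composed of primes dividing $MW$ have a convergent sum of reciprocals, so $\sum_{t:\kappa_t=\kappa}1/t\ll1/\kappa$. Therefore
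\[
\big\|\E^{\log}_{t\le N}\rho_{i,t,N}\big\|_2^2\ll\frac1{(\log N)^2}\sum_{\kappa\le k_N}\frac{\kappa\log N}{\kappa^2}\ll1 .
\]

It remains to find the limiting law of $y_i$ modulo each fixed integer. Under logarithmic averaging $t$ equidistributes in $\widehat\Z$, so we may work prime by prime with $t$ uniform in $\Z_q$. At a generic prime, $y_i$ is the product of the uniform element $k_t$ and an independent unit, so it is uniform. At a prime dividing $MW$, we have $y_i=a_i+\sigma Mt+L_i(z)$ with $z\in MW\Z_q^d$ independent of $t$, so $y_i$ is uniform on $a_i+M\Z_q$.
\end{proof}

By Lemma \ref{l:sieve}, the logarithmic average over $t\le N$ of each integral in \eqref{e:C} tends to a limit that is at most $M\e$. Together with \eqref{e:beta}, this gives
\[
\limsup_{N\to\infty}\E^{\log}_{t\le N}1_B(a_1+Mt)\,C(t,N)\ge\eta-(2r+1)M\e>\e .
\]
So some non-exceptional $t$ and some $N\ge t$ have $1_B(a_1+Mt)C(t,N)>0$. For a set of $z$ of positive mean we then have $x=x(t,z)\in\Z^d$ and $k_t\psi(x)\in B^r$. By \eqref{e:large}, one of these $x$ is $R$-large. This proves Proposition \ref{p:composite}, and with it Proposition \ref{p:sets} and Theorem \ref{t:rec}. \qed

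\subsection{The proofs of the corollaries}

\begin{proof}[Proof of Corollary \ref{c:eq}]
Parametrize the integer solutions by a tuple $\psi$ of forms on $\Z^{r-1}$. These forms are non-constant. Since $b\ne0$ they are linearly independent, so they are distinct and $(\mathrm T)$ holds. Condition $(\mathrm L_\infty)$ holds for $J=[r]$ by hypothesis. It holds for smaller $J$ because we can solve the homogeneous equation for a variable outside $J$. For $(\mathrm L_p)$, choose $i$ with $\ord_pa_i$ minimal, and take $y_i=b/a_i\in\Z_p$ and all other coordinates zero. Now apply Theorem \ref{t:rec} and the correspondence principle.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:DE}]
For $\psi=(1,1+L_1,\dots,1+L_r)$ the local conditions hold, and we may take $e=(1,0)$. Let $P$ be as in Proposition \ref{p:composite} and put $M=\prod_{p\in P}p^n$. If $n$ is large, the given set has positive upper logarithmic density in some class $m\bmod M$ with $\ord_pm<n$ for all $p\in P$. The list $F=(m)$ and the set $\cC=\{(m,0)\}$ form a $\delta$-configuration for every $\delta>0$, and $M$ is adapted to it. So Proposition \ref{p:composite} applies.
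\end{proof}

\section{Failure of the principle for quadratic patterns}

In this section we prove Theorem \ref{t:quad}. Put
\[
R_1=\frac{m+n}m,\qquad R_2=\frac{2m+n}n,
\]
so that the pattern is a multiple of $(1,R_1,R_2,R_1R_2)$. We extend multiplicative functions to $\Q_{>0}$.

\subsection{There is no obstruction from multiplicative functions}
Call $(m,n)\in\Q_{>0}^2$ \emph{good} for a coloring $\chi$ of $\Q_{>0}$ if $\chi(m)=\chi(m+n)$ and $\chi(n)=\chi(2m+n)$.

By Rado's theorem, every finite coloring has a monochromatic set $\{b,a,a+b,a+2b\}$. If the coloring records the parity of $\ord_2$ and the odd part modulo $4$, then $\ord_2b>\ord_2a$. Otherwise $a+b$ or $a+2b$ would have valuation $\ord_2b+1$. Similarly, if the coloring records the last non-zero ternary digit, then $\ord_3b>\ord_3a$.

Taking $(m,n)=(b,a)$ gives a good pair with $\ord_2m>\ord_2n$. Using the coloring $y\mapsto(\chi(y),\chi(y/2))$ and taking $(m,n)=(a/2,b)$ gives a good pair with $\ord_3n>\ord_3m$. By compactness, finitely many pairs of either kind suffice for a given number of colors.

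Let $\chi$ have $\ell$ colors. Let $\cC_2$ be a finite set of pairs of the first kind that works for $\ell^2$ colors, and let $F$ be the set of values of $m,n,m+n,2m+n$ on it. Let $\cC_3$ be a finite set of pairs of the second kind that works for $\ell^{|F|}$ colors. For large $N$, every element of $3^N\cC_2+2^N\cC_3$ satisfies both inequalities.

Choose $(m',n')\in\cC_3$ good for the coloring $y\mapsto(\chi(3^Na+2^Ny))_{a\in F}$. Then choose $(m'',n'')\in\cC_2$ good for
\[
a\mapsto\big(\chi(3^Na+2^Nm'),\ \chi(3^Na+2^Nn')\big).
\]
The pair $(m,n)=3^N(m'',n'')+2^N(m',n')$ is good for $\chi$.

Apply this to the coloring by the short arcs containing the values of the functions in $\mathcal F$. We get that $f(R_1)$ and $f(R_2)$ are as close to $1$ as we wish, for all $f\in\mathcal F$. Scale $(m,n)$ to coprime integers. Then $m$ is even, $n$ is odd, $3\mid n$ and $3\nmid m$. Multiplying by a large integer that is $\pm1$ modulo $6$ gives $m\equiv2$ and $n\equiv3\pmod6$, and does not change $R_1$ or $R_2$. This proves the first assertion.

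\subsection{The coloring}
The construction is a symmetric version of the tame symbol of algebraic $K$-theory \cite{Mil}. Let $\mathcal P$ be the set of odd primes $p\equiv2\pmod3$. For $p\in\mathcal P$ choose a homomorphism $c_p:\mathbb F_p^\times\to\T$ with $c_p(-1)=1/2$. Extend it to a homomorphism on $\Q^\times$ by setting $c_p(p)=0$. Define
\[
\Theta(y)=\sum_{p\in\mathcal P}\ord_p(y)\,c_p(y)\in\T,
\]
and color $y\in\N$ by the arc $[j/4,(j+1)/4)$ that contains $\Theta(y)$. By bilinearity,
\begin{multline}\label{e:defect}
\Theta(y)-\Theta(yR_1)-\Theta(yR_2)+\Theta(yR_1R_2)\\
=\sum_{p\in\mathcal P}\big(\ord_p(R_1)\,c_p(R_2)+\ord_p(R_2)\,c_p(R_1)\big).
\end{multline}

To evaluate the right side, divide $m$ and $n$ by their greatest common divisor, which is prime to $6$. An odd prime $p$ then divides at most one of $m$, $n$, $m+n$ and $2m+n$. Modulo $p$ we have
\[
p\mid m\Rightarrow R_2\equiv1,\qquad p\mid n\Rightarrow R_1\equiv1,\qquad p\mid m+n\Rightarrow R_2\equiv-1,\qquad p\mid2m+n\Rightarrow R_1\equiv-1.
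\]
So \eqref{e:defect} equals $\frac12\sum_{p\in\mathcal P}\ord_p\big((m+n)(2m+n)\big)$. The number $(m+n)(2m+n)$ is odd and is congruent to $2m^2\equiv2$ modulo $3$. Hence it has an odd number of prime factors in $\mathcal P$, counted with multiplicity, and \eqref{e:defect} equals $1/2$.

If the four values of $\Theta$ were in one half-open arc of length $1/4$, the left side of \eqref{e:defect} would be represented by a real number in $(-1/2,1/2)$. So no pattern is monochromatic. \qed

\end{document}
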